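\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\I}{\infty}
\newcommand{\Lebn}[2]{\lVert #1 \rVert_{L^{#2}}}
\newcommand{\Jbr}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\l{\lambda}

\begin{document}
\title[Large time behavior for 2D-SP system]{Large time behavior of energy solutions to the Schr\"odinger-Poisson system in the plane}
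\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar Schr\"odinger-Poisson system is globally well-posed in the energy class by a theorem of Masaki. We find the exact growth of these solutions. In the repulsive case, the kinetic energy of every nonzero solution is an explicit multiple of $\log t+\frac12\log\log t$ up to a bounded error. The mass spreads on the scale $t\sqrt{\log t}$, and every limit profile is a critical point of a logarithmic energy. No smallness, symmetry or finite variance is assumed. For radial data of finite variance and arbitrary size, we also obtain the sharp decay of the field and of the $L^p$ norms with $p<6$, and the sharp growth of the higher Sobolev norms.
\end{abstract}
\maketitle

\section{Introduction}
We are concerned with the large time behavior of solutions to
\begin{equation}\label{eq:oSP}
\left\{
\begin{aligned}
&i\d_t u+\frac12\Delta u=\l Pu,\quad (t,x)\in\R^{1+2},\\
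&P=-\frac1{2\pi}\log|x|*|u|^2,\\
&u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
where $\l\in\R$. The energy class is the space $\HH$ with norm
\[
\|u\|_{\HH}=\|u\|_{H^1}+\Lebn{\sqrt{\log\Jbr{x}}\,u}2,\qquad \Jbr x=(1+|x|^2)^{1/2}.
\]
Masaki \cite{Ma} proved that \eqref{eq:oSP} is globally well-posed in $\HH$. Thus each $u_0\in\HH$ gives a solution $u\in C(\R;\HH)$, which depends continuously on $u_0$ on bounded time intervals and conserves
\[
M=\Lebn u2^2,\qquad
E=\frac12\Lebn{\nabla u}2^2-\frac{\l}{4\pi}\iint\log|x-y|\,|u(x)|^2|u(y)|^2dxdy.
\]
In the repulsive case $\l>0$ the potential energy is not bounded below, and the a priori bound of \cite{Ma} deteriorates with the length of the time interval. Our purpose is to replace that bound by the true asymptotics, in the whole class $\HH$.

The model to have in mind is a uniformly charged disc of radius $R(t)$, with velocity field $\dot Rx/R$. It obeys $R\ddot R=\kappa$, so that $R(t)\sim\ell(t)$, where
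\[
\kappa:=\frac{\l M}{2\pi},\qquad \ell(t):=t\sqrt{2\kappa\log t}.
\]
Dolbeault and Rein \cite{DR} obtained a Lyapunov functional by rescaling with $R(t)$. It contains $\Lebn{(\nabla-i\dot Rx/R)u}2$, which is finite only if $xu\in L^2$. We replace $\dot Rx/R$, outside a large disc, by the velocity field of a stationary outflow in a logarithmic potential. This field has size $\sqrt{\log|x|}$, which is exactly the weight of $\HH$. The new functional is not monotone. The main step is to show that its error is integrable in time, which we do by an argument of De Giorgi type.

Let $\mu_t$ be the rescaled density and $\sigma$ the uniform measure on the unit disc:
\[
d\mu_t=M^{-1}\ell(t)^2|u(t,\ell(t)y)|^2dy,\qquad d\sigma=\pi^{-1}{\bf 1}_{|y|\le1}\,dy.
\]
Set $I(\mu)=-\iint\log|y-z|\,d\mu(y)d\mu(z)$. We call a probability measure $\mu$ without atoms \emph{critical} if
\begin{equation}\label{eq:crit}
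S(\mu,\phi):=\frac12\iint\frac{(\phi(y)-\phi(z))\cdot(y-z)}{|y-z|^2}d\mu(y)d\mu(z)-\int y\cdot\phi\,d\mu=0
\end{equation}
for all $\phi\in C_0^\I(\R^2;\R^2)$. This says that $I(\mu)+\int|y|^2d\mu$ is stationary under smooth deformations of the plane. The unique minimizer of this functional is $\sigma$, and $I(\sigma)=1/4$ (see \cite{ST}). The main result is as follows. Negative times are covered by passing to $\overline{u(-t)}$.

\begin{theorem}\label{thm:main}
Let $\l>0$ and $u_0\in\HH\setminus\{0\}$. The following hold as $t\to\I$.
\begin{enumerate}
\item We have
\begin{align*}
\Lebn{\nabla u(t)}2^2&=\frac{\l M^2}{2\pi}\Big(\log t+\frac12\log\log t\Big)+O(1),\\
\Lebn{\sqrt{\log\Jbr x}\,u(t)}2^2&=M\log t+O(\sqrt{\log t}).
\end{align*}
\item $\Lebn{\nabla|u(t)|}2=O(1)$ and $\Lebn{u(t)}4^4=O((\log t)^{-1/2})$.
\item The family $\mu_t$ is tight. Each weak limit point $\mu$ is critical, is supported in $\{|y|\le A_*\}$, and satisfies
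\[
\int|y|^2d\mu=\frac12,\qquad \mu(B(y,r))\le Cr\quad(y\in\R^2,\ r>0),
\]
where $A_*$ and $C$ are absolute constants. If $\mu$ is absolutely continuous, then $\mu=\sigma$.
\item If moreover $xu_0\in L^2$, then $\Lebn{\nabla|u(t)|}2\to0$, all limit points have the same energy $I(\mu)=I_*\ge1/4$, and
\[
\Lebn{\nabla u(t)}2^2=2E+\kappa M(\log\ell(t)-I_*)+o(1).
\]
The equality $I_*=1/4$ holds if and only if $\mu_t\to\sigma$ weakly.
\end{enumerate}
\end{theorem}

\begin{corollary}
If $\l>0$, every nonzero energy solution satisfies $\|u(t)\|_{\HH}\sim(1+\sqrt\kappa)\sqrt{M\log|t|}$ as $|t|\to\I$.
\end{corollary}

\begin{remark}
There are singular critical measures, such as the uniform measure on the circle $|y|=1/\sqrt2$. We expect that they never occur as limits, but we do not prove this for general data. The corresponding convergence question in dimension two is left open in \cite{DR}. When $xu_0\in L^2$, parts (1) and (2) can be deduced from the functional of \cite{DR}. The point of these two parts is that finite energy suffices.
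\end{remark}

\subsection{Further results}
For radial data of any size we obtain sharp decay rates.

\begin{theorem}\label{thm:radial}
Let $\l>0$, and let $u_0\in H^1\setminus\{0\}$ be radial with $xu_0\in L^2$. The following hold as $t\to\I$.
\begin{enumerate}
\item $\Lebn{\nabla|u(t)|}2=O(t^{-5/6})$.
\item The density of $\mu_t$ converges to that of $\sigma$ strongly in $L^q$ for $1\le q<3$. In particular, for $2\le p<6$,
\[
\Lebn{u(t)}p\sim\sqrt M\,(\l Mt^2\log t)^{\frac1p-\frac12},\qquad
\Lebn{\nabla P(t)}\I\sim\frac{M}{2\pi\ell(t)}.
\]
\item If $u_0\in H^k$ for an integer $k\ge1$, then $\|u(t)\|_{H^k}/(\log t)^{k/2}$ stays between two positive constants.
\end{enumerate}
\end{theorem}

The key here is a nonlinear pseudo-conformal law (Lemma \ref{lem:pc}), in which the modulating velocity depends on the mass enclosed by the circle through $x$. We do not claim that the exponent $5/6$ or the range $p<6$ is optimal.

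The attractive case is elementary, and we record it for comparison.

\begin{theorem}\label{thm:attr}
Let $\l<0$, $u_0\in\HH\setminus\{0\}$ and $\mathbf p=\Im\int\overline{u_0}\nabla u_0\,dx$. There are points $X(t)=t\mathbf p/M+O(t/\sqrt{\log t})$ such that $u(t,\cdot+X(t))$ is bounded in $\HH$ as $t\to\I$. If $\mathbf p\ne0$, then $\Lebn{\sqrt{\log\Jbr x}\,u(t)}2^2=M\log t+O(1)$.
\end{theorem}

Let us comment on related work. Polynomial upper bounds for Hartree equations with growing interactions are given in \cite{Ma2}, and lower bounds for logarithmic energies in \cite{DFJ}. The scale $t\sqrt{\log t}$ was established for radial, compactly supported solutions of the planar Vlasov-Poisson system in \cite{BMP}. Carles and Gallagher \cite{CG} found the same scale, a universal profile and logarithmic growth of Sobolev norms for the local nonlinearity $u\log|u|^2$. Like them, we pass to the limit in the hydrodynamic equations on a slow time scale. We also use modulated energies in the spirit of \cite{Br}, the symmetrization of \cite{De}, and the interaction Morawetz computation of \cite{PV}.

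Section \ref{sec:pre} contains preliminary material. Theorems \ref{thm:main}, \ref{thm:radial} and \ref{thm:attr} are proved in Sections \ref{sec:proof}, \ref{sec:radial} and \ref{sec:attr}, respectively.

\section{Preliminaries}\label{sec:pre}
\subsection{Normalization and regularity}
Let $\l>0$. Replacing $u$ by
\[
(\kappa M)^{-1/2}e^{\frac i2t\log\kappa}u(t/\kappa,x/\sqrt\kappa),
\]
we may assume $M=\kappa=1$, and we do so until Section \ref{sec:attr}. The equation becomes
\[
i\d_tu+\frac12\Delta u=Vu,\qquad V=-\log|x|*\rho,\qquad\rho=|u|^2.
\]
For a measure $\mu$ we write $F_\mu=\frac{x}{|x|^2}*\mu$, and we set $F=F_\rho=-\nabla V$. Note that $\Lebn F\I\le C_q(\Lebn\rho1+\Lebn\rho q)$ for $q>2$.

\begin{lemma}\label{lem:reg}
If $u_0\in\HH\cap H^k$ with $k\ge2$, then $u\in L^\I_{\rm loc}(\R;H^k)$, and for $t\ge0$
\begin{equation}\label{eq:Hk}
\Lebn{\nabla^ku(t)}2\le C_k\Lebn{\nabla^ku_0}2+C_k\int_0^t(\Lebn F\I+\Lebn u4^2)\Lebn{\nabla^{k-1}u}2\,dt'.
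\end{equation}
If $u_0\in\mathcal S$, then $u\in C^\I(\R;\mathcal S)$.
\end{lemma}
\begin{proof}
Assume inductively that $u\in L^\I_{\rm loc}H^{k-1}$. The Gagliardo-Nirenberg and Hardy-Littlewood-Sobolev inequalities give, for $0\le l\le k-1$,
\begin{gather*}
\Lebn{|\nabla^lF||\nabla^{k-1-l}u|}2\le C\Lebn F\I\Lebn{\nabla^{k-1}u}2+C\Lebn{\nabla^{k-1}F}4\Lebn u4,\\
\Lebn{\nabla^{k-1}F}4\le C\Lebn{\nabla^{k-1}\rho}{4/3}\le C\Lebn u4\Lebn{\nabla^{k-1}u}2.
\end{gather*}
Hence a difference quotient $w$ of $\nabla^{k-1}u$ solves $i\d_tw+\frac12\Delta w-Vw=f$, with $\Lebn f2$ bounded by a multiple of the integrand in \eqref{eq:Hk}. Since $V$ is real and Lipschitz in $x$, the usual $L^2$ estimate applies and gives \eqref{eq:Hk}.

If $u_0\in\mathcal S$, all derivatives of $F$ are therefore bounded locally in time. The same $L^2$ estimate, with truncated weights, then bounds $x^\beta\d^\alpha u$ by induction on $|\beta|$ and, for each $\beta$, on $|\alpha|$.
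\end{proof}

We compute with Schwartz solutions of unit mass, radial if $u_0$ is radial, and pass to the limit in the time-integrated relations by continuous dependence in $\HH$. If $xu_0\in L^2$, we choose data converging also in $L^2(|x|^2dx)$. The solutions then converge in this norm locally uniformly in time, because
\[
\Big|\frac d{dt}\Lebn{(|x|-a)_+u}2\Big|\le\|\nabla u\|_{L^2(|x|>a)}\qquad(a\ge0).
\]

\subsection{A modulated energy identity}
Set $j=\Im(\overline u\nabla u)$ and $\Pi=\Re(\nabla u\otimes\nabla\overline u)$. The local conservation laws are
\begin{equation}\label{eq:hydro}
\d_t\rho+\dv j=0,\qquad\d_tj+\dv\Pi-\frac14\nabla\Delta\rho=\rho F.
\end{equation}
For a real vector field $b$ we write $\nabla_b=\nabla-ib$ and $J=j-b\rho=\Im(\overline u\nabla_bu)$. Recall that $|\nabla|u||\le|\nabla_bu|$.

\begin{lemma}\label{lem:mod}
Let $u$ be a Schwartz solution. Let the gradient field $b$ and the real function $U$ be locally Lipschitz in $(t,x)$, with polynomial bounds in $x$ on them and their first derivatives. Then
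\begin{align*}
\frac d{dt}\Big(\frac12\Lebn{\nabla_bu}2^2+\int U\rho\Big)
={}&-\int\nabla b:\Re(\nabla_bu\otimes\overline{\nabla_bu})+\frac14\int\Delta\rho\,\dv b\\
&+\int(F+\nabla U-\d_tb-b\cdot\nabla b)\cdot J\\
&+\int(\d_tU+b\cdot\nabla U)\rho.
\end{align*}
\end{lemma}
\begin{proof}
The quantity in parentheses is $\frac12\Lebn{\nabla u}2^2-\int b\cdot j+\int(\frac12|b|^2+U)\rho$. The first term has derivative $\int F\cdot j$. Differentiate the others by \eqref{eq:hydro}, and substitute $j=J+b\rho$ and $\nabla u=\nabla_bu+ibu$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Let $R\ddot R=1$, $R(0)=1$, $\dot R(0)=0$. We use the two time variables
\[
v=\dot R=\sqrt{2\log R},\qquad s=\log R=\frac{v^2}2,
\]
for which $dv=dt/R$ and $ds=v\,dt/R$. We consider only $s\ge1$. Since $t=\int_0^ve^{w^2/2}dw\sim R/v$, we have $R\sim\ell$. In this section we may therefore define the rescaled measure by $y=x/R$. We denote it by $\mu_s$ or $\mu_v$, according to the variable in use. Conservation of energy reads
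\begin{equation}\label{eq:energy}
\Lebn{\nabla u}2^2=2E+\log R-I(\mu_s).
\end{equation}

\subsection{A truncated Lyapunov functional}
For $A\ge2$ define
\begin{align*}
b_A&=\frac vRx,&U_A&=\frac{|y|^2}2&&\text{if }|y|\le A,\\
b_A&=A\sqrt{2\log\frac{|x|}A}\,\frac x{|x|},&U_A&=A^2\Big(\frac12+\log\frac{|y|}A\Big)&&\text{if }|y|\ge A.
\end{align*}
Both are continuous across $|y|=A$, and $b_A$ is the gradient of a convex function. Write $b_A=v(1-\theta_A)y$. Then $\theta_A=0$ for $|y|\le A$, and $0\le\theta_A\le1$ because $v\ge1$. In each of the two regions one checks that
\begin{equation}\label{eq:bA}
\d_tb_A+b_A\cdot\nabla b_A=\nabla U_A,\qquad\d_tU_A+b_A\cdot\nabla U_A=-\frac vRA^2\theta_A.
\end{equation}
Our functional is
\[
\LL_A(s)=\frac12\Lebn{\nabla_{b_A}u}2^2+\int U_A\,d\mu_s+\frac12I(\mu_s).
\]
It is finite and continuous on the unit-mass elements of $\HH$. We have $U_A\ge U_2\ge2\log(1+|y|)-C_0$ with an absolute constant $C_0$, and $|y-z|\le(1+|y|)(1+|z|)$. Hence
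\begin{equation}\label{eq:coer}
\LL_A+C_0\ge\frac12\Lebn{\nabla_{b_A}u}2^2+\int\log(1+|y|)\,d\mu_s+\frac12I_+(\mu_s),
\end{equation}
where $I_+(\mu)=\iint\log_+(1/|y-z|)\,d\mu(y)d\mu(z)$.

To smooth the corner of $b_A$, we average in $A$. Fix $0\le\omega\in C_0^\I((0,1))$ with integral one. For $a\ge2$ and $0<h\le a$, set
\[
\LL_{a,h}=\int\LL_A\,\omega_{a,h}(A)\,dA,\qquad\omega_{a,h}(A)=\frac1h\omega\Big(\frac{A-a}h\Big).
\]
We also put
\[
N(s,r)=\mu_s(\{|y|>r\}),\qquad K_a=\int_{|x|\le aR}\Big|\Big(\nabla-i\frac vRx\Big)u\Big|^2dx.
\]

\begin{lemma}\label{lem:lyap}
Let $u$ be a Schwartz solution. If at time $s$ a number $B\in(0,a)$ satisfies
\begin{equation}\label{eq:G}
\frac1a+\int_0^B\frac{N(s,r)}{(a-r)^2}dr\le a,
\end{equation}
then, with an absolute constant $C$,
\begin{equation}\label{eq:lyap}
\frac d{ds}\LL_{a,h}+K_a\le\frac12N(s,B)^2+Ch^{-2}e^{-2s}.
\end{equation}
Furthermore, for all $s\ge1$,
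\begin{equation}\label{eq:tail}
N(s,a+3h)\le\frac8{h^2s}\big(\LL_{a,h}+\LL_{a+2h,h}+2C_0\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\frac d{dt}\frac12I(\mu_s)=\frac v{2R}-\int F\cdot j$ and $\int x\cdot F\rho=\frac12$. Lemma \ref{lem:mod}, \eqref{eq:bA} and $\nabla b_A\ge0$ thus give, for $A\ge a$,
\begin{equation}\label{eq:LA}
\frac{d\LL_A}{ds}\le-K_a-A^2\int\theta_A\,d\mu_s+\int\theta_A\,y\cdot F_{\mu_s}d\mu_s+\frac R{4v}\int\Delta\rho\,\dv b_A\,dx.
\end{equation}

Split the source of $F_{\mu_s}$ into $|z|>B$ and $|z|\le B$. The map $y\mapsto y-\theta_Ay=b_A/v$ is monotone, and $\theta_A$ vanishes on $|y|\le B$. So the first part contributes
\[
\frac12\iint_{|y|,|z|>B}\frac{(\theta_A(y)y-\theta_A(z)z)\cdot(y-z)}{|y-z|^2}d\mu_s(y)d\mu_s(z)\le\frac12N(s,B)^2.
\]
For $|y|\ge A>|z|$ we have $|y|/|y-z|\le A/(A-|z|)$. Also, $\int_{|z|\le B}(A-|z|)^{-1}d\mu_s$ is at most the left side of \eqref{eq:G}. Hence the second part contributes at most $A^2\int\theta_A\,d\mu_s$, and it is absorbed.

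Next, $\dv b_A=\frac vRg(|y|/A)$, where $g$ depends on $v$ but not on $A$, $0\le g\le2$, and $g=2$ on $[0,1]$. The average $\overline g(r)=\int g(r/A)\omega_{a,h}(A)dA$ is constant for $r\le a$. Moreover,
\[
|(r\d_r)^2\overline g|=\Big|\int g(r/A)\,(1+A\d_A)^2\omega_{a,h}(A)\,dA\Big|\le C\frac{a^2}{h^2}.
\]
Thus $|\Delta_y\overline g|\le Ch^{-2}$. After integration by parts, the average of the last term of \eqref{eq:LA} is at most $Ch^{-2}R^{-2}$. This proves \eqref{eq:lyap}.

For $|y|>A$ we have $\d_A|b_A|\ge v-1/v\ge v/2$. So if $A\in[a,a+h]$ and $A'\in[a+2h,a+3h]$, then $|b_{A'}-b_A|\ge hv/2$ on $|y|>a+3h$. Therefore
\[
\frac{h^2s}2N(s,a+3h)\le\Lebn{(b_{A'}-b_A)u}2^2\le2\Lebn{\nabla_{b_A}u}2^2+2\Lebn{\nabla_{b_{A'}}u}2^2.
\]
Using \eqref{eq:coer} and averaging in $A$ and $A'$, we obtain \eqref{eq:tail}.
\end{proof}

\subsection{Confinement of the rescaled mass}
The error in \eqref{eq:lyap} is quadratic in the tail, while \eqref{eq:tail} is linear in the functional. We exploit this gain.

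\begin{lemma}\label{lem:conf}
There is an absolute constant $A_*$ such that every energy solution satisfies $N(s,A_*)=O(s^{-5/9})$. For every $a\ge A_*+1$,
\begin{equation}\label{eq:bound}
\sup_{s\ge1}\LL_{a,1}(s)<\I,\qquad\int_1^\I K_a\,ds<\I.
\end{equation}
\end{lemma}
\begin{proof}
First let $u$ be a Schwartz solution. Let $L\ge1$ be an absolute constant to be chosen, and put $A_*=10L$. Take $s_0\ge1$ with $\LL_A(1)\le s_0$ for $2\le A\le A_*$, and set $\delta(s)=\min(1,(s_0/s)^{1/9})$. We claim that
\begin{equation}\label{eq:boot}
N(s,A_*-Ld)\le d^5\qquad\text{for all }d\ge\delta(s).
\end{equation}
This is trivial for $d\ge1$, and hence for $s\le s_0$.

Suppose that \eqref{eq:boot} holds up to a time $s\ge s_0$. Fix $d\in[\delta(s),1]$, and put $h=Ld$ and $a=A_*-4h\ge6L$. At a time $s'\in[1,s]$, choose
\[
d'=\max(d,\delta(s')),\qquad B=A_*-8Ld'.
\]
If $r=A_*-Lw\le B$, then $w\ge8d'$. So $a-r\ge Lw/2$ and $N(s',r)\le\min(1,w^5)$. The left side of \eqref{eq:G} is thus at most
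\[
\frac1a+\frac4L\int_0^\I\frac{\min(1,w^5)}{w^2}dw=\frac1a+\frac5L\le a.
\]
The same is true with $a+2h$ in place of $a$. Moreover $N(s',B)\le(8d')^5$ and $\int_1^\I\delta^{10}ds\le10s_0$. Integrating \eqref{eq:lyap}, we get
\[
\LL_{a,h}(s)+\LL_{a+2h,h}(s)+2C_0\le C(s_0+sd^{10}+d^{-2}),
\]
with $C$ independent of $L$ and $u$. Since $1/s\le s_0/s\le d^9$, \eqref{eq:tail} gives
\[
N(s,A_*-Ld)\le\frac{8C}{L^2}(d^7+d^8+d^5)\le\frac12d^5
\]
if $L$ is large. As $N$ and $\delta$ are continuous, \eqref{eq:boot} holds for all $s$.

In particular $N(s,A_*)\le\delta(s)^5$, which is square integrable. If $a\ge A_*+1$, then \eqref{eq:G} holds with $B=A_*$. So \eqref{eq:lyap} and \eqref{eq:coer} give \eqref{eq:bound}. The bounds depend on $u$ only through the values $\LL_A(1)$ with $A$ in a bounded set. They therefore pass to all energy solutions.
\end{proof}

\subsection{Growth of the norms}
\begin{proof}[Proof of Theorem \ref{thm:main} (1) and (2)]
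By \eqref{eq:coer} and \eqref{eq:bound}, for each $a$ there is $C$ such that
\begin{equation}\label{eq:unif}
\Lebn{\nabla|u|}2^2+K_a+\int\log(1+|y|)\,d\mu_s+I_+(\mu_s)\le C\qquad(s\ge1).
\end{equation}
Hence $I(\mu_s)$ is bounded, and \eqref{eq:energy} gives the first formula of (1).

Next, $\int\log\Jbr x\rho\,dx-\log R=\frac12\int\log(R^{-2}+|y|^2)d\mu_s$. This is bounded above by \eqref{eq:unif}. It is bounded below by
\begin{align*}
-\int_{1/R}^1\mu_s(B(0,r))\frac{dr}r&\ge-\sqrt s\Big(\int_0^1\mu_s(B(0,r))^2\frac{dr}r\Big)^{1/2}\\
&\ge-\sqrt s\,(I_+(\mu_s)+\log2)^{1/2}.
\end{align*}
This proves the second formula.

Finally, every unit square $Q$ satisfies $\|u\|_{L^2(Q)}^4\log(R/2)\le I_+(\mu_s)$. Summing the Gagliardo-Nirenberg inequality over unit squares, we find
\[
\Lebn u4^4\le C\sup_Q\|u\|_{L^2(Q)}^2\,\big\||u|\big\|_{H^1}^2\le Cs^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Limit profiles}
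\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Tightness follows from \eqref{eq:unif}. Let $v_k\to\I$ and $\mu_{v_k}\to\mu$ weakly. By Lemma \ref{lem:conf}, $\mu$ is supported in $\{|y|\le A_*\}$. By lower semicontinuity $I_+(\mu)<\I$, so $\mu$ has no atoms.

Take $b=vx/R$. Let $\psi$ and $\phi$ be scalar and vector test functions supported in $|y|\le a$, and set $\Phi=\int\phi(y)\cdot J\,dx$. Then $|\Phi|\le C\sqrt{K_a}$. From \eqref{eq:hydro} and $R\ddot R=1$ we get
\begin{align}
\frac d{dv}\int\psi\,d\mu_v={}&\int\nabla\psi(y)\cdot J\,dx,\label{eq:mass}\\
\frac{d\Phi}{dv}+v\Phi={}&S(\mu_v,\phi)+\int\nabla\phi(y):\Re(\nabla_bu\otimes\overline{\nabla_bu})\,dx\label{eq:mom}\\
&-\frac1{4R^2}\int\Delta\dv\phi\,d\mu_v.\notag
\end{align}
Since $ds=v\,dv$, \eqref{eq:bound} implies
\[
\int_{v_k}^{2v_k}\sqrt{K_a}\,dv\le\Big(\log2\int_{v_k}^\I K_a\,v\,dv\Big)^{1/2}\to0.
\]
By \eqref{eq:mass}, $\mu_{v_k'}\to\mu$ for every choice of $v_k'\in[v_k,2v_k]$. The kernel in \eqref{eq:crit} is bounded and is continuous off the diagonal, which is a null set for $\mu\otimes\mu$. So $S(\mu_v,\phi)\to S(\mu,\phi)$ uniformly for $v\in[v_k,2v_k]$. Now take the mean of \eqref{eq:mom} over this interval. The means of all the other terms tend to zero, because $\Phi$ is bounded and $\int_{v_k}^{2v_k}(|\Phi|+K_a)dv\to0$. Hence $\mu$ is critical. Taking $\phi=y$ near the support of $\mu$ gives $\int|y|^2d\mu=1/2$.

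Identify $\R^2$ with $\mathbb C$. For a smooth complex function $f$, \eqref{eq:crit} applied to $f$ and $if$ gives
\[
\frac12\iint\frac{f(y)-f(z)}{y-z}d\mu(y)d\mu(z)=\int\overline yf(y)\,d\mu(y).
\]
Take $f(y)=\int\psi(w)(w-y)^{-1}dw$ with $\psi\in C_0^\I$, where $dw$ is area measure. Fubini's theorem applies because $I_+(\mu)<\I$. We find that $\mathcal C(w)=\int(w-y)^{-1}d\mu(y)=\overline{F_\mu(w)}$ satisfies, almost everywhere,
\[
\frac12\mathcal C(w)^2=\int\frac{\overline y\,d\mu(y)}{w-y}=\overline w\,\mathcal C(w)-\int\frac{\overline w-\overline y}{w-y}d\mu(y).
\]
Therefore $|F_\mu(w)|\le2|w|+\sqrt2$. Since $2\pi\mu=\dv F_\mu$, testing with a cutoff function gives $\mu(B(y,r))\le Cr$.

Suppose that $d\mu=\varrho\,dy$. Mollify the kernel $y/|y|^2$ with a radial mollifier. Since $F_\mu$ is locally bounded, dominated convergence gives $S(\mu,\phi)=\int\phi\cdot(F_\mu-y)\varrho\,dy$. Thus the gradient of $w=\log|y|*\mu-|y|^2/2$ vanishes almost everywhere on $\Omega=\{\varrho>0\}$. By \cite[Theorem 1.1]{APR}, if $w$ and $\Delta w$ are locally integrable, then $\Delta w=0$ almost everywhere on $\{\nabla w=0\}$. Hence $\varrho=\pi^{-1}{\bf1}_\Omega$ and $|\Omega|=\pi$. Among sets of area $\pi$, the unit disc is the only minimizer of $\int_\Omega|y|^2dy$, and the minimum is $\pi/2$. So $\mu=\sigma$.
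\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (4)]
We can now take $A=\I$, which gives the functional of \cite{DR}. With $K=K_\I$ and $Q=\int|y|^2d\mu_v$, Lemma \ref{lem:mod} shows that
\[
2\LL_\I=K+Q+I(\mu_v),\qquad\frac{d\LL_\I}{ds}=-K.
\]
Thus $K$ and $Q$ are bounded, $\LL_\I$ converges, and $\int K\,ds<\I$. Let $v_k$ and $\mu$ be as above. The mean of $K$ over $[v_k,2v_k]$ tends to $0$. By \eqref{eq:mom} with $\phi=y$, the mean of $Q$ tends to $1/2$.

To treat $I(\mu_v)$, let $\alpha(x)=(|x|^2+\eps^2)^{1/2}$, and let primes denote evaluation at $x'$. By \eqref{eq:hydro},
\begin{align*}
\frac d{dt}\iint\nabla\alpha(x-x')\cdot j\rho'={}&\iint\nabla^2\alpha(x-x'):\Big(\Pi\rho'-j\otimes j'+\frac14\nabla\rho\otimes\nabla\rho'\Big)\\
&+\iint\nabla\alpha(x-x')\cdot F\rho\rho'.
\end{align*}
The first integral is nonnegative by the Cauchy-Schwarz inequality, since $\alpha$ is convex and even and $\rho\Pi=j\otimes j+\frac14\nabla\rho\otimes\nabla\rho$. The second equals
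\[
\frac12\iiint\frac{(\nabla\alpha(x_1-x_3)-\nabla\alpha(x_2-x_3))\cdot(x_1-x_2)}{|x_1-x_2|^2}\rho(x_1)\rho(x_2)\rho(x_3).
\]
The fraction is nonnegative. As $\eps\to0$ it tends to
\[
(1-\cos\vartheta)\frac{|x_1-x_3|+|x_2-x_3|}{|x_1-x_2|^2},
\]
where $\vartheta$ is the angle of the triangle at $x_3$. This is at least $1/(2|x_1-x_2|)$ when $|x_1-x_2|$ is the longest side. Since $\Lebn j1\le Cv$ by (1), Fatou's lemma and symmetry give
\[
\int_{v_k}^{2v_k}T(v)\,dv\le Cv_k,\qquad T(v):=\iiint\frac{d\mu_v^{\otimes3}}{\operatorname{diam}\{y_1,y_2,y_3\}}.
\]
Also
\[
\mu_v^{\otimes2}(\{|y-z|\le r\})^2\le\int\mu_v(B(y,r))^2d\mu_v(y)\le2rT(v).
\]
So the mean of $\iint\log_+(r/|y-z|)d\mu_v^{\otimes2}$ is $O(\sqrt r)$, uniformly in $k$. The truncated kernel $-\log\max(|y-z|,r)$ passes to the limit because $Q$ is bounded. Hence the mean of $I(\mu_v)$ tends to $I(\mu)$.

We conclude that $I(\mu)=2\lim\LL_\I-\frac12=:I_*$, which does not depend on $\mu$. At the times $v_k$ themselves we have $\liminf Q\ge\frac12$ and $\liminf I(\mu_{v_k})\ge I_*$, while $K+Q+I(\mu_{v_k})\to\frac12+I_*$. Hence $K\to0$ and $I(\mu_{v_k})\to I_*$. By tightness, these limits hold as $v\to\I$. The assertions now follow from \eqref{eq:energy}, the inequality $\Lebn{\nabla|u|}2^2\le K$, and the minimizing property of $\sigma$.
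\end{proof}

\section{Sharp decay of radial solutions}\label{sec:radial}
Let $u$ be radial, $r=|x|$ and $t\ge1$. Set
\[
m(t,r)=\int_{|x|<r}\rho\,dx,\qquad n=\pi t^2\rho,\qquad\eta=\frac{t^2m}{r^2}.
\]
Then $F=mx/r^2$, and $\eta$ is the mean of $n$ over the disc of radius $r$.

\subsection{A nonlinear pseudo-conformal law}
We look for a velocity field $\frac xt(1+\Theta(\eta))$. Where $\eta$ is small, it will solve Newton's equation with force $m/r$ exactly, for each fixed $m$. Elsewhere the defect will be the gradient of a potential $mW(\eta)$.

\begin{lemma}\label{lem:ode}
Let $0<\eps\le1/6$ and $\eta_1=\eps(1-\eps)$. For $\eta\ge\eta_1$ put $\zeta=\sqrt{\eta_1/\eta}$ and
\[
\Theta(\eta)=\eps\Big(\frac2\zeta-1\Big),\qquad W(\eta)=\int_\zeta^1\frac{(1-w)^2}w\,dw.
\]
Set $W=0$ on $[0,\eta_1]$. Then $\Theta$ extends to a function in $C^1([0,\I))\cap C^2((0,\I))$ with $\Theta(0)=0$ such that, with $\chi=2\eta\Theta'-\Theta$ and $\Lambda=\eta\Theta''/\Theta'$,
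\begin{gather}
\chi\le\eps,\qquad2\eta^2W'=\eta-\Theta(1-\chi),\qquad2\eta W'\Theta\ge10\eps W,\label{eq:th1}\\
0<\Theta'\le\frac32,\qquad-\frac12\le\Lambda\le\frac58,\label{eq:th2}\\
\Theta'\ge1,\qquad\eta\Theta'-\Theta\le\min\Big(\frac1{24},C\eta^2\Big)\qquad\text{for }\eta\le\eta_1.\label{eq:th3}
\end{gather}
\end{lemma}
\begin{proof}
For $\eta\ge\eta_1$ we have $\chi=\eps$, $\Theta'=\zeta/(1-\eps)$, $\Lambda=-1/2$ and $2\eta W'=(1-\zeta)^2$. This gives \eqref{eq:th2} and the first two relations of \eqref{eq:th1}. For the third, note that $(1-\zeta)^2(2-\zeta)/\zeta-10W$ vanishes at $\zeta=1$, and that its derivative in $\zeta$ is $-2(1-\zeta)(1-2\zeta)^2/\zeta^2\le0$.

For $\eta\le\eta_1$ write $\eta=\eta_1e^{-2\tau}$, and let a dot denote $d/d\tau$. We solve
\[
\dot\Theta=-(1+z)\Theta,\qquad\Theta\dot z=1-(1-2\chi)z,\qquad\chi:=z\Theta,
\]
with $(\Theta,z)=(\eps,1)$ at $\tau=0$. The first equation says that $\chi=2\eta\Theta'-\Theta$. The system gives $\dot\chi=-(1-\chi)(z-1)$, and hence $\Theta(1-\chi)=\eta$.

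Since $\dot z=2$ when $z=1$, we have $z>1$ for $\tau>0$. Thus $0<\chi\le\eps$, and then $z\le1/(1-2\eps)\le3/2$. So the solution exists for all $\tau\ge0$, \eqref{eq:th1} holds, and
\[
\Theta'=\frac{1+z}{2(1-\chi)}\in\Big[1,\frac32\Big].
\]
Put $Y=\dfrac{(1-\chi)(z-1)}{\Theta(1+z)}$, so that $\dot z=(1+z)(z-Y)$. Logarithmic differentiation gives
\[
\Lambda=\frac{Y-1}2,\qquad\dot Y=\frac{2Y(z^2-Y)}{z-1}\quad(\tau>0).
\]
As $Y(0)=0$, we obtain $0\le Y\le9/4$. This proves \eqref{eq:th2}. It also shows that $z-1\le C\Theta\le C\eta$, so $\Theta'\to1$ as $\eta\to0$. Since $\eta\Theta'-\Theta=\Theta(z-1)/2$, \eqref{eq:th3} follows. Finally, $\Theta$, $\Theta'$ and $\Lambda$ match at $\eta_1$.
\end{proof}

\begin{lemma}\label{lem:pc}
Let $u$ be a radial Schwartz solution, let $b=\frac xt(1+\Theta(\eta))$, and set
\[
H_\eps(t)=\frac12\Lebn{\nabla_bu}2^2+\int mW(\eta)\rho\,dx.
\]
Then $t^{10\eps}H_\eps(t)$ is nonincreasing.
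\end{lemma}
\begin{proof}
The function $\eta=\int_0^1n(t,\sqrt w\,x)\,dw$ is smooth and nonnegative, with bounded Hessian. So $|\nabla\eta|^2\le C\eta$. By \eqref{eq:th2}, $b$ is $C^1$ and $\dv b$ is locally Lipschitz in $x$.

Regard $\mathsf b=\frac rt(1+\Theta(\eta))$ and $\mathsf U=mW(\eta)$ as functions of the independent variables $(t,r,m)$. We identify $j$ and $J$ with their radial components. Then
\[
\d_rm=2\pi r\rho,\qquad\d_tm=-2\pi rj,\qquad\rho|\nabla_bu|^2-J^2=\frac14(\d_r\rho)^2.
\]
In Lemma \ref{lem:mod} the two terms containing $\mathsf U_m$ cancel, and we obtain
\begin{gather*}
\frac{dH_\eps}{dt}=-\int\mathsf b_r|\nabla_bu|^2+\int\Big(\frac mr+\mathsf U_r-\mathsf b_t-\mathsf b\mathsf b_r\Big)J+\int(\mathsf U_t+\mathsf b\mathsf U_r)\rho-\mathcal Q,\\
\mathcal Q=\frac14\int2\pi r\mathsf b_m(\d_r\rho)^2dx+\frac14\int\d_r\rho\,\d_r\dv b\,dx.
\end{gather*}
A direct computation gives
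\begin{gather*}
\mathsf b_r=\frac{1-\chi}t,\qquad\mathsf b_t+\mathsf b\mathsf b_r=\frac r{t^2}\Theta(1-\chi),\qquad r\mathsf b_m=t\Theta',\\
\frac mr+\mathsf U_r=\frac r{t^2}(\eta-2\eta^2W'),\qquad\mathsf U_t+\mathsf b\mathsf U_r=-\frac{2m}t\eta W'\Theta.
\end{gather*}
By \eqref{eq:th1}, the coefficient of $J$ vanishes. Since $2(1-\eps)\ge10\eps$, we get
\[
\frac{dH_\eps}{dt}\le-\frac{10\eps}tH_\eps-\mathcal Q.
\]

It remains to show that $\mathcal Q\ge0$. Put $\xi=\log r^2$, $\alpha=\d_\xi\eta=n-\eta$, $\beta=\d_\xi\alpha$ and $\gamma=\alpha^2/\eta$. Then
\begin{equation}\label{eq:Gamma}
\dv b=\frac2t(1+\Gamma),\qquad\Gamma:=\Theta+\Theta'(n-\eta),
\end{equation}
and so
\[
\mathcal Q=\frac2{t^3}\int_{\{m>0\}}\big(2\Theta'(\alpha+\beta)^2+\Theta''\alpha^2(\alpha+\beta)\big)d\xi.
\]
The integrand equals
\[
\d_\xi\Big(2\Theta'\alpha^2+\frac12\Theta'\alpha\gamma\Big)+\Theta'\Big[2\alpha^2+2\beta^2-\Lambda\alpha\gamma+\Big(\Lambda-\frac32\Big)\beta\gamma+\frac{1-\Lambda}2\gamma^2\Big].
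\]
At both ends of the interval $\{m>0\}$, $\alpha$ tends to zero and $\gamma$ is bounded. So the first term integrates to zero. Minimizing in $\alpha$ and $\beta$, we see that the bracket is at least $\frac18(\frac74-\Lambda-2\Lambda^2)\gamma^2$. This is nonnegative by \eqref{eq:th2}.
\end{proof}

\subsection{Decay estimates}
\begin{proof}[Proof of Theorem \ref{thm:radial}]
At $t=1$ we have $|b|\le r+C$ and $mW\le C_\eps+\log_+(1/r)$. So $H_\eps(1)$ is bounded along a sequence of Schwartz approximations. We work with such a sequence, and all the constants below are uniform along it.

\emph{Step 1.} Lemma \ref{lem:pc} with $\eps=1/6$ gives
\begin{equation}\label{eq:53}
\Lebn{\nabla|u|}2^2\le\Lebn{\nabla_bu}2^2\le Ct^{-5/3},
\end{equation}
which proves (1).

We now use the variable $a=r^2/t^2$. Then $da=dx/(\pi t^2)$ on radial functions, $m=a\eta=\int_0^an\,da$, and $\int_0^\I n\,da=1$. Fix a small $\delta>0$, and apply Lemma \ref{lem:pc} with $\eps=\delta/8$. Suppose that $\eta(a)>\delta$. On the shell where $m$ lies between $m(a)/2$ and $m(a)$, we have $\eta\ge\delta/2\ge4\eta_1$. Hence $H_\eps\ge c\,m(a)^2\ge c\,\delta^2a^2$. It follows that
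\begin{equation}\label{eq:core}
\eta\le\delta\qquad\text{for }a\ge a_*(t):=C_\delta\,t^{-5\delta/8}.
\end{equation}

\emph{Step 2.} From now on $b$ and $\Theta$ refer to $\eps=1/6$, and $c$ denotes positive constants depending on $q$ and $\delta$. Fix $q\in(2,3)$, and choose $\nu>1/3$ with $\nu(q-1)<2/3$. By \eqref{eq:53} and the Gagliardo-Nirenberg inequality, $\int n^kda\le C_kt^{(k-1)/3}$ for every $k\ge1$. Taking $k$ large, we obtain
\begin{equation}\label{eq:high}
\int_{n>t^\nu}n^{q+1}da=O(t^{-1}).
\end{equation}
Set
\[
\tilde n=\min(n,t^\nu),\qquad G(t,n)=\tilde n^q+q\tilde n^{q-1}(n-\tilde n),\qquad\mathcal N=\int G\,da.
\]
By \eqref{eq:high}, $\mathcal N$ differs from $\int n^qda$ and from $\int\tilde n^qda$ by $O(t^{-1})$. Also $\int t|G_t|\,da=O(t^{-1})$.

By \eqref{eq:hydro} and \eqref{eq:Gamma}, $(\d_t+b\cdot\nabla)n=-\frac2t\Gamma n-\pi t^2\dv J$. Since $nG_n-G=(q-1)\tilde n^q$, we get
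\[
t\frac{d\mathcal N}{dt}=-2(q-1)\int\tilde n^q\Gamma\,da+t\int G_{nn}\nabla n\cdot J\,dx+O(t^{-1}).
\]
Here $|\nabla n||J|\le2n|\nabla_bu|^2$ and $nG_{nn}\le Ct^{\nu(q-1)}$. So the middle term is $O(t^{-c})$ by \eqref{eq:53}.

\emph{Step 3.} We bound $\Gamma$ from below. If $\eta\le\eta_1$, then $\Gamma\ge n-\min(\frac1{24},C\eta^2)$ by \eqref{eq:th3}. If $\eta\ge\eta_1$, then $\Gamma=\frac65\zeta n+\frac16(\zeta^{-1}-1)$. In both cases $\Gamma\ge-1/24$, and $\Gamma\ge1/2$ when $n\ge1$. Hence
\[
\int_0^{a_*}\tilde n^q\Gamma\,da\ge\frac12\int_0^{a_*}\tilde n^qda-a_*.
\]
For $a\ge a_*$, \eqref{eq:core} gives $\Gamma\ge\tilde n-C\delta\eta$ and $\eta\le a^{-1}(a_*+\int_{a_*}^an\,da)$. By Hardy's inequality and \eqref{eq:high},
\[
\int_{a_*}^\I\eta^{q+1}da\le C_q\int_{a_*}^\I\tilde n^{q+1}da+O(t^{-c}).
\]
Since $\tilde n^q\eta\le\tilde n^{q+1}+\eta^{q+1}$, it follows that
\[
\int_{a_*}^\I\tilde n^q\Gamma\,da\ge\vartheta\int_{a_*}^\I\tilde n^{q+1}da-O(t^{-c}),\qquad\vartheta:=1-C_q'\delta.
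\]
Put $\tau=\log t$. Young's inequality gives $(q-1)\tilde n^{q+1}\ge\frac q{2\tau}\tilde n^q-(2\tau)^{-q}\tilde n$. Combining these bounds, we obtain for $\tau\ge2$
\[
\frac{d\mathcal N}{d\tau}\le-\frac{\vartheta q}\tau\mathcal N+2\vartheta(2\tau)^{-q}+O(e^{-c\tau}).
\]
If $\delta$ is small, then $\vartheta q>q-1$, and integration yields
\[
(2\tau)^{q-1}\int n^qda\le\frac\vartheta{\vartheta q-q+1}+O(\tau^{q-1-\vartheta q}).
\]
This inequality passes from the approximations to $u$.

\emph{Step 4.} Let $\varrho_t$ be the density of $\mu_t$. Since $\ell^2=2t^2\tau$, we have $\Lebn{\varrho_t}q^q=\pi^{1-q}(2\tau)^{q-1}\int n^qda$. Letting $t\to\I$ and then $\delta\to0$, we find
\[
\limsup_{t\to\I}\Lebn{\varrho_t}q^q\le\pi^{1-q}=\Lebn{\pi^{-1}{\bf1}_{|y|\le1}}q^q.
\]
So every limit point of $\mu_t$ is absolutely continuous, and equals $\sigma$ by Theorem \ref{thm:main} (3). By uniform convexity the convergence is strong in $L^q$. Since the masses agree, it is also strong in $L^1$. As $q>2$, it follows that $F_{\mu_t}\to F_\sigma$ uniformly, and $\Lebn{F_\sigma}\I=1$. This proves (2).

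In particular $\Lebn F\I+\Lebn u4^2\le C/R(t)$ for $t\ge0$. Since $dv=dt/R$, \eqref{eq:Hk} and Theorem \ref{thm:main} (1) give $\Lebn{\nabla^ku}2\le C(1+v)^k$ by induction on $k$. The lower bound in (3) follows from $\Lebn{\nabla u}2^k\le C\Lebn{\nabla^ku}2$.
\end{proof}

\section{Remarks on the attractive case}\label{sec:attr}
\begin{proof}[Proof of Theorem \ref{thm:attr}]
We keep the notation $\rho$ and $j$. For $\l<0$, the norm $\|u(t)\|_{H^1}$ is bounded by \cite{Ma}. Conservation of energy then bounds $\iint\log\Jbr{x-y}\rho(x)\rho(y)\,dxdy$. So there are points $X(t)$ such that
\begin{equation}\label{eq:X}
\int\log\Jbr{x-X(t)}\rho(t,x)\,dx\le C.
\end{equation}
By Peetre's inequality, uniformly in $z\in\R^2$,
\begin{equation}\label{eq:Peetre}
\int\log\Jbr{x-z}\rho(t,x)\,dx=M\log\Jbr{X(t)-z}+O(1).
\end{equation}
The left side is Lipschitz in $t$, uniformly in $z$. Taking $z=X(t')$, we get $|X(t)-X(t')|\le C$ for $|t-t'|\le1$. Hence $|X(t)|\le C_1T$ for $0\le t\le T$ and $T\ge2$, with some $C_1\ge1$.

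Choose $\phi\in C_0^\I(\R^2;\R^2)$ with $\phi(x)=x$ for $|x|\le2C_1$. By \eqref{eq:X} and the conservation of $\int j\,dx=\mathbf p$, we have for $0\le t\le T$
\begin{gather*}
\int T\phi(x/T)\rho\,dx=MX(t)+O(T/\log T),\\
\frac d{dt}\int T\phi(x/T)\rho\,dx=\mathbf p+O\big(\|u\|_{L^2(|x|>2C_1T)}\big)=\mathbf p+O((\log T)^{-1/2}).
\end{gather*}
Integration over $[0,T]$ gives the formula for $X(T)$. The last assertion is \eqref{eq:Peetre} with $z=0$.
\end{proof}

\end{document}
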